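\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\LC{\C[t^{\pm1}]}\def\ii{\mathbf{i}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}
\def\ul#1{\underline{#1}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lk}{Lk}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\title{Twisted signatures and Casson--Gordon invariants from triangulations}
\author{Claude}
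\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a finite-dimensional formula for the Atiyah--Patodi--Singer invariant of any unitary representation of any closed oriented $3$-manifold: it is the average spectral asymmetry of an explicit unitary matrix built from a triangulation. In rank one, no average is needed. This computes the Casson--Gordon signatures of a knot themselves, whereas twisted Blanchfield pairings only give their differences, and it normalises the twisted signature function of every unitary representation. The same matrix computes all Cheeger--Gromov invariants, and bounds them by twice the number of tetrahedra in a simplicial triangulation.
\end{abstract}
\maketitle

\section{Introduction}

The Levine--Tristram signature of a knot can be read off from a Seifert matrix. Its non-abelian refinements, due to Casson--Gordon, Atiyah--Patodi--Singer and Cheeger--Gromov, are harder to reach: they are defined either with an auxiliary $4$-manifold or with the spectrum of a differential operator. The purpose of this article is to express all of them in terms of a triangulation of the relevant $3$-manifold. We begin with the question from knot concordance that leads to this problem.

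\subsection{Casson--Gordon invariants and twisted signatures}

Let $K$ be a knot. Write $M_K$ for its $0$-framed surgery, $M_n\to M_K$ for the $n$-fold cyclic cover, and $\Sigma_n(K)$ for the $n$-fold branched cover of $S^3$. Casson and Gordon associate to a character $\chi\colon H_1(\Sigma_n(K))\to\Z_m$ a Witt class $\tau(K,\chi)\in W(\C(t))\otimes\Q$, whose averaged signatures $\sign^{av}_\omega\tau(K,\chi)$, for $\omega\in S^1$, obstruct sliceness~\cite{CG86}.

Borodzik, Conway and Politarczyk extract a signature function $\sigma_{N,\alpha}$ from the twisted Blanchfield form $\Bl_\alpha(N)$ of a $3$-manifold $N$ and a unitary acyclic representation $\alpha$ over $\LC$. When $\chi$ is non-trivial of prime power order and $\alpha(n,\chi)$ is the corresponding metabelian representation, they prove in~\cite[Theorem~1.2]{BCP2} that
\begin{equation}\label{eq:BCP}
\sigma^{av}_{M_K,\alpha(n,\chi)}(\omega)=-\sign^{av}_\omega\tau(K,\chi)+\sign_1^{av}\tau(K,\chi).
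\end{equation}
This makes the difference on the right computable~\cite{BCP3}, but leaves two gaps. First, it applies to one family of representations. Second, it does not give the constant $\sign_1^{av}\tau(K,\chi)$. The Blanchfield form cannot supply this constant, because winding number zero satellites can change the constant while preserving the form~\cite[Subsection~4.5]{BCP2}.

The natural setting for both issues is the invariant $\rho(N,\alpha)\in\R$ of a closed oriented $3$-manifold and a representation $\alpha\colon\pi_1(N)\to U(d)$. If $\alpha$ extends over a $4$-manifold $W$ with $\partial W=N$, then by~\cite[Theorem~2.4]{APS},
\begin{equation}\label{eq:APS}
\rho(N,\alpha)=d\sign W-\sign_\alpha W.
\end{equation}
In general no multiple of $(N,\alpha)$ bounds, and the definition is analytic. Known formulas treat Casson--Gordon invariants of genus one knots~\cite{Gilmer}, abelian representations given by surgery diagrams~\cite{CF,Toffoli}, and particular families of $SU(2)$-representations~\cite{BHKK}. The absence of a general analysis-free definition of such spectral invariants is pointed out in~\cite{BHK}.

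\subsection{A finite formula for the rho invariant}

Triangulate $N$ and write $\#N$ for the number of tetrahedra. A \emph{cocycle} $g$ assigns matrices $g_{ij}=g_{ji}^{-1}\in U(d)$ to the oriented edges, with $g_{ij}g_{jk}=g_{ik}$ on each triangle. It is \emph{generic} if no $g_{ij}$ has $1$ as an eigenvalue. A choice $u=(u_v)$ of one unitary matrix per vertex gives a cocycle $g^u_{ij}=u_i^{-1}g_{ij}u_j$ with the same holonomy. If no edge is a loop, as in a simplicial triangulation, then $g^u$ is generic for almost every $u$.

Construction~\ref{cons:S} associates to a generic cocycle a unitary matrix $S(g)$ of size $2d\,\#N$, with one block for each tetrahedron. For a unitary matrix $U$, we set
\[\eta(U)=\sum\Big(1-\frac{\theta}{\pi}\Big),\]
where the sum runs over the eigenvalues $e^{\ii\theta}$ of $U$ with $0<\theta<2\pi$, counted with multiplicity. We abbreviate $\eta(S(g))$ to $\eta(N,g)$. Our main result is the following.

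\begin{theorem}\label{thm:Main}
Let $N$ be a closed oriented triangulated $3$-manifold, let $\alpha\colon\pi_1(N)\to U(d)$ be any representation, and let $g$ be a cocycle with holonomy $\alpha$.
\begin{enumerate}
\item If no edge is a loop, then
\[\rho(N,\alpha)=\int\eta(N,g^u)\,du,\]
where the $u_v\in U(d)$ are independent and Haar distributed. In particular $|\rho(N,\alpha)|\le 2d\,\#N$.
\item If $g$ is generic, then
\[\rho(N,\alpha)=\eta(N,g)-\sum_{\Delta}\Phi(g|_\Delta),\]
where $\Delta$ runs over the tetrahedra of $N$ and $\Phi$ is the universal bounded function defined in~\eqref{eq:Phi}.
\item If $d=1$, then $\Phi=0$. Thus $\rho(N,\alpha)=\eta(N,g)$ for every generic $g$.
\end{enumerate}
\end{theorem}

For $d\geq2$, the function $\Phi$ is an integral over $U(d)$, and we do not have a closed form for it.

\subsection{Consequences for twisted signatures}

A unitary representation $\alpha$ over $\LC$ specialises to a representation $\alpha_\omega$ in $U(d)$ for each $\omega\in S^1$. The next statement extends~\eqref{eq:BCP} to all such $\alpha$. If $\alpha$ is not acyclic, then $\Bl_\alpha(N)$ is taken on the torsion submodule of $H_1(N;\LC^d_\alpha)$, as in~\cite{Powell}.

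\begin{theorem}\label{thm:Twisted}
Let $N$ be a closed oriented $3$-manifold and let $\alpha\colon\pi_1(N)\to GL_d(\LC)$ be unitary. Then $\Bl_\alpha(N)$ is representable. If $A(t)$ is a Hermitian matrix representing it and $g$ is a generic cocycle with holonomy $\alpha_1$, then for every $\omega\in S^1$,
\[\rho(N,\alpha_\omega)=\sign A(\omega)-\sign A(1)+\eta(N,g)-\sum_\Delta\Phi(g|_\Delta).\]
In particular $\sigma^{av}_{N,\alpha}(\omega)=\rho^{av}(N,\alpha_\omega)-\rho^{av}(N,\alpha_1)$.
\end{theorem}

Here the dependence on $\omega$ is a translation of work of Farber and Levine~\cite{FL}. The new ingredient is the constant term.

We return to knots. Let $\phi\colon\pi_1(M_n)\to n\Z\cong\Z$ be induced by abelianisation, set $\xi_m=e^{2\pi\ii/m}$, and consider the rank one representation $\psi=t^\phi\xi_m^\chi$ of $\pi_1(M_n)$. Under the hypotheses of~\eqref{eq:BCP}, the form $\Bl_\psi(M_n)$ is isometric to $\Bl_{\alpha(n,\chi)}(M_K)$; see~\cite[Subsection~4.1]{BCP2}.

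\begin{theorem}\label{thm:CG}
Let $K$ be a knot and let $\chi\colon H_1(\Sigma_n(K))\to\Z_m$ be a character, with $n$ and $m$ arbitrary. Let $g$ be a generic cocycle with holonomy $\xi_m^\chi$ on a triangulation of $M_n$, and let $A(t)$ represent $\Bl_\psi(M_n)$. Then for every $\omega\in S^1$,
\[\sign^{av}_\omega\tau(K,\chi)=-\eta(M_n,g)+\sign A(1)-\sign^{av}A(\omega).\]
Moreover, for all but finitely many $\omega$, we have $\sign^{av}_\omega\tau(K,\chi)=-\eta(M_n,g_\omega)$, where $g_\omega$ is any generic cocycle with holonomy $\psi_\omega$.
\end{theorem}

Subtracting the values at $\omega$ and at $1$ gives back~\eqref{eq:BCP}. The missing constant is obtained from the eigenvalues of a single matrix, which can be taken over a cyclotomic field.

\subsection{Von Neumann invariants}

The higher order analogues of Casson--Gordon signatures in~\cite{COT} are the Cheeger--Gromov invariants $\rho^{(2)}(N,\varphi)$ of homomorphisms $\varphi\colon\pi_1(N)\to\Gamma$. We give them the same sign as in~\eqref{eq:APS}. For these invariants, free generators take the place of random matrices.

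\begin{theorem}\label{thm:L2}
Let $N$ be a closed oriented $3$-manifold, triangulated without loops, and let $g$ be a $\Gamma$-valued cocycle with holonomy $\varphi\colon\pi_1(N)\to\Gamma$, where $\Gamma$ is any group. Let $\mathbb{F}$ be the free group with one generator $u_v$ per vertex. Then
\[\rho^{(2)}(N,\varphi)=\eta(N,g^u),\]
where the right-hand side is computed over the von Neumann algebra of $\Gamma*\mathbb{F}$. In particular,
\[|\rho^{(2)}(N,\varphi)|\le2\,\#N.\]
\end{theorem}

For simplicial triangulations, Cha proved such a bound with the constant $363090$ and raised the problem of improving it~\cite{Cha}. The smallest earlier constant for arbitrary $N$ that we know of is Lim's $189540$~\cite{Lim}. We do not claim that $2$ is optimal.

\subsection{Outline of the proof}

Theorem~\ref{thm:Main} is proved in three steps. We first write the twisted signature of a triangulated $4$-manifold as a single Maslov index, which splits into a boundary term and one term per $4$-simplex. Next, we show that the terms of the $4$-simplices average to zero, so the average of the boundary term satisfies~\eqref{eq:APS}. Finally, an argument with tensor powers shows that~\eqref{eq:APS} and a boundedness condition characterise $\rho$.

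Several ingredients have a history. The form attached to three Lagrangians goes back to Wall~\cite{Wall} and Meyer~\cite{Meyer}; see also~\cite{Thomas}. Its expression by eigenvalues appears in~\cite{CLM} and in the gluing formulas of~\cite{KL,Toffoli}. Ranicki and Sullivan gave a semi-local formula for the untwisted signature~\cite{RS}, and Neumann gave a simplicial formula for the Chern--Simons and eta invariants of hyperbolic manifolds~\cite{Neumann}. Averaging over choices at the vertices is used for the Euler class in~\cite{IT}. The tensor power argument is in the spirit of vanishing theorems for bounded cohomology~\cite{MM}.

\subsection*{Organisation}
Section~\ref{sec:Lag} contains the linear algebra and the construction of $S(g)$. Section~\ref{sec:Local} proves the local signature formula, and Section~\ref{sec:Rho} deduces Theorem~\ref{thm:Main}. In Section~\ref{sec:App}, we prove Theorems~\ref{thm:Twisted}, \ref{thm:CG} and~\ref{thm:L2}, and work out an example.

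\subsection*{Conventions}
Manifolds are compact, smooth and oriented, and boundaries are oriented with the outward normal first. A triangulation is a $\Delta$-complex structure compatible with the PL structure. The faces of a simplex are those of the standard simplex, and are regarded as distinct even if they are identified in the manifold. We write $f\in\partial\Delta$ if $f$ is a codimension one face of $\Delta$ with the boundary orientation.

Forms are linear in the first variable and $\ii=\sqrt{-1}$. The signature of a skew-Hermitian form $s$ is that of $-\ii s$. A superscript $av$ denotes the mean of the two one-sided limits on $S^1$. The sign of the Blanchfield form is as in~\cite[Subsection~4.4]{BCP2}, where the intersection form of a suitable $4$-manifold $W$ represents $-\Bl(\partial W)$.

\section{Lagrangians and unitary matrices}\label{sec:Lag}

In Subsection~\ref{sub:Simplex} we study Lagrangians placed at the vertices of a simplex, in Subsection~\ref{sub:Maslov} we relate the Maslov index to $\eta$, and in Subsection~\ref{sub:S} we define $S(g)$.

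\subsection{Lagrangians on a simplex}\label{sub:Simplex}

Let $E$ be a finite-dimensional complex vector space with a non-singular Hermitian or skew-Hermitian form $[-,-]$. Suppose that each vertex $i$ of a simplex carries a Lagrangian $\Lambda_i=\Lambda_i^\perp\subset E$. For a face $\sigma$, set
\[\cL_\sigma=\bigoplus_{i\in\sigma}\Lambda_i,\qquad \ul{w}=\sum_{i\in\sigma}w_i\in E\quad(w\in\cL_\sigma),\qquad T_\sigma=\{w\in\cL_\sigma\mid\ul{w}=0\}.\]
These spaces increase with $\sigma$, so they serve as coefficients for cochains. An $\cL$-valued cochain $c$ assigns elements $c(\sigma)=-c(-\sigma)\in\cL_\sigma$ to oriented faces, and $\delta c(\sigma)=\sum_{\sigma'\in\partial\sigma}c(\sigma')$. The map $c\mapsto\ul{c}$ is a chain map to $E$-valued cochains, whose kernel consists of the $T$-valued cochains.

The same definitions apply on a triangulated manifold $X$, given a flat bundle $E$ of such spaces and a Lagrangian in the fibre over each vertex. Separating the summands $\Lambda_v$ gives
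\begin{equation}\label{eq:Links}
H^k(X;\cL)\cong\bigoplus_v\widetilde H^{k-1}(\Lk(v);\Lambda_v).
\end{equation}

For an oriented triangle $f=(i,j,k)$ and $w,w'\in T_f$, put
\[s_f(w,w')=[w_i,w'_j]=-[w_i,w_k']=[w_j,w'_k].\]
The equalities hold because the $\Lambda$'s are isotropic. They show that $s_f$ only depends on the orientation of $f$, that $s_{-f}=-s_f$, and that $s_f$ is skew-Hermitian if $[-,-]$ is Hermitian, and vice versa. For an oriented tetrahedron $\Delta$, we consider the space of $T$-valued $2$-cocycles
\[L_\Delta=\Big\{(w^f)\in\bigoplus_{f\in\partial\Delta}T_f\ \Big|\ \sum_fw^f=0\in\cL_\Delta\Big\}.\]

\begin{lemma}\label{lem:Simplex}
The following assertions hold.
\begin{enumerate}
\item If $y\in C^1(f;\cL)$ and $x\in C^0(f;E)$ satisfy $\ul{y}=\delta x$, then $\delta y(f)\in T_f$, and for all $w'\in T_f$,
\begin{equation}\label{eq:Key}
s_f(\delta y(f),w')=\sum_{l\in f}[x_l,w'_l].
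\end{equation}
\item The form $\bigoplus_{f\in\partial\Delta}s_f$ has signature zero.
\item If the $\Lambda_i$ are pairwise transverse, then each $s_f$ is non-singular and $L_\Delta$ is a Lagrangian.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y(ij)=(\lambda_{ij},-\lambda_{ji})\in\Lambda_i\oplus\Lambda_j$. The hypothesis of (1) says that $p_{ij}:=x_i+\lambda_{ij}$ equals $p_{ji}$. The element $w=\delta y(f)$ satisfies $\ul w=\delta\delta x(f)=0$ and $w_i=p_{ij}-p_{ik}$. Hence
\[\sum_l[x_l,w'_l]=[p_{ij},w'_i+w'_j]+[p_{ik},w'_k]=-[w_i,w'_k]=s_f(w,w').\]

We move on to (2). Since $H^2(\Delta;\cL)=0$ by~\eqref{eq:Links} and $H^1(\Delta;E)=0$, the elements of $L_\Delta$ are exactly the $\delta y$ with $\ul y=\delta x$ for some $x$. The $x$ that occur are those with $x_i-x_j\in\Lambda_i+\Lambda_j$ for all $i,j$. By~\eqref{eq:Key}, the pairing of $\delta y$ with $w'\in\bigoplus T_f$ is $\sum_l[x_l,\delta w'(\Delta)_l]$. Thus $w'\in L_\Delta^\perp$ if and only if $\delta w'(\Delta)$ is a sum of vectors $(v,-v)\in\Lambda_i\oplus\Lambda_j$ with $v\in\Lambda_i\cap\Lambda_j$. Such a vector lies in the radical of $s_f$ for each $f$ containing $i$ and $j$. It follows that $L_\Delta^\perp$ is the sum of $L_\Delta$ and a subspace of the radical, which proves (2).

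In the transverse case, this subspace is zero. Moreover $T_f$ projects isomorphically onto $\Lambda_i$ and onto $\Lambda_j$, which are dually paired. This proves (3).
\end{proof}

\subsection{The Maslov index}\label{sub:Maslov}

Let $(F,s)$ be a non-singular skew-Hermitian space. The \emph{Maslov index} $\mu(\cA,\cB,\cC)$ of three Lagrangians is the signature of the Hermitian form $s(a,b')$ on
\[\{(a,b,c)\in\cA\oplus\cB\oplus\cC\mid a+b+c=0\}.\]
It is alternating, and is a cocycle by Lemma~\ref{lem:Simplex}(2).

Fix an $s$-orthogonal splitting $F=F^+\oplus F^-$ such that $\mp\ii s$ is positive definite on $F^\pm$, and use these forms as inner products. Each Lagrangian $\cA$ is the graph of a unitary isomorphism $U_\cA\colon F^-\to F^+$. Set
\[m(\cA,\cB)=\eta(U_\cA U_\cB^{-1})=-m(\cB,\cA).\]
The next lemma is well known; see~\cite{CLM,KL}. We include a proof that also works over von Neumann algebras.

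\begin{lemma}\label{lem:Maslov}
We have $\mu(\cA,\cB,\cC)=m(\cA,\cB)+m(\cB,\cC)+m(\cC,\cA)$.
\end{lemma}
\begin{proof}
Identify $F^+$ and $F^-$ with one Hilbert space $H\neq0$, so that Lagrangians become unitaries. Let $\epsilon(U_0,U_1,U_2)$ be the difference of the two sides, divided by $\dim H$. This is a left-invariant cocycle on the unitary group, bounded independently of $H$.

Suppose that the $U_j$ are scalars $z_j$. If two of them coincide, then both sides vanish. Otherwise, the Maslov form takes the value
\begin{equation}\label{eq:Scalar}
-\ii\,\frac{(z_0-z_1)(z_1-z_2)(z_2-z_0)}{z_0z_1z_2}
\end{equation}
on a generator, and both sides equal $-1$ or $1$ according to whether or not $(z_0,z_1,z_2)$ is in counterclockwise order. By the spectral theorem, $\epsilon$ vanishes on commuting triples.

The cocycle $e(U,V)=\epsilon(1,U,UV)$ defines a central extension of the unitary group by $\R$, with a section $U\mapsto\widetilde U$. If $U$ and $V$ commute, then $\widetilde U\widetilde V=\widetilde{UV}=\widetilde V\widetilde U$. Consequently, if $U_1,V_1$ commute with $U_2,V_2$, then
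\[e(U_1U_2,V_1V_2)=e(U_1,V_1)+e(U_2,V_2).\]
On $H\otimes H$, this gives $e(U\otimes U,V\otimes V)=2e(U,V)$. Iterating and using boundedness, we get $e=0$.
\end{proof}

\subsection{The matrix of a cocycle}\label{sub:S}

Let $g$ be a generic cocycle on a triangulated manifold. It defines a flat bundle $V$ with fibre $\C^d$ at each vertex, in which $g_{ij}$ is the transport from $j$ to $i$. We apply Subsection~\ref{sub:Simplex} to
\[E=V\oplus\C^d,\qquad[(p,q),(p',q')]=\langle p,p'\rangle-\langle q,q'\rangle,\qquad\Lambda_v=\{(q,q)\mid q\in\C^d\}.\]
Genericity means that the Lagrangians at the ends of each edge are transverse. In coordinates, with $i$ any vertex of $\sigma$, $g_{ii}=1$ and $f=(i,j,k)$, we have
\begin{equation}\label{eq:Coord}
T_\sigma=\Big\{(q_l)_{l\in\sigma}\ \Big|\ \sum_lq_l=0=\sum_lg_{il}q_l\Big\},\qquad s_f(q,q')=\langle(g_{ji}-1)q_i,q'_j\rangle.
\end{equation}
Thus $\dim T_f=d$ and $\dim T_\Delta=2d$. Let $T_f^\pm$ be the positive and negative spectral subspaces of $-\ii s_f$ with respect to the standard inner product on $T_f\subset(\C^d)^3$. Note that $T_{-f}^+=T_f^-$.

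\begin{construction}\label{cons:S}
Let $g$ be a generic cocycle on a closed oriented triangulated $3$-manifold $N$. Set $H=\bigoplus_fT_f^+$, where $f$ runs over all \emph{oriented} triangles, with the inner product $\bigoplus_f(-\ii s_f)$. Its dimension is $2d\,\#N$. Define $\partial_\pm\colon H\to\bigoplus_\Delta T_\Delta$, where the tetrahedra carry the orientation of $N$, by
\[(\partial_+x)_\Delta=\sum_{f\in\partial\Delta}x_f,\qquad(\partial_-x)_\Delta=\sum_{f\in\partial\Delta}x_{-f}.\]
We set $S(g)=\partial_+^{-1}\partial_-$ and $\eta(N,g)=\eta(S(g))$.
\end{construction}

To see that this makes sense, consider $F_N=\bigoplus_f(T_f,s_f)$, summed over oriented triangles, so that $F_N^+=H$. Each oriented triangle lies in the boundary of exactly one tetrahedron. Hence $F_N$ contains the Lagrangians
\[\cA_N=\bigoplus_\Delta L_\Delta,\qquad\cB_N=\{w\mid w^{-f}=-w^f\text{ for all }f\}.\]
Since $\cA_N\cap F_N^\pm=0$, the maps $\partial_\pm$ are injective, and so they are isomorphisms by a dimension count. The equation $\partial_+y=\partial_-x$ says that $(y_f-x_{-f})_f\in\cA_N$. Therefore $S(g)=U_{\cA_N}U_{\cB_N}^{-1}$ is unitary and
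\begin{equation}\label{eq:EtaIsM}
\eta(N,g)=m(\cA_N,\cB_N).
\end{equation}
Reversing the orientation exchanges $\partial_+$ and $\partial_-$, so $\eta(-N,g)=-\eta(N,g)$.

\section{A local formula for the twisted signature}\label{sec:Local}

This section is devoted to the following result, which is the topological core of the paper.

\begin{proposition}\label{prop:Local}
Let $W$ be a triangulated $4$-manifold with boundary $N$, and let $g$ be a generic cocycle on $W$ with holonomy $\alpha$. Then
\[\sign_\alpha W-d\sign W=\sum_P\eta(\partial P,g)-\eta(N,g),\]
where $P$ runs over the $4$-simplices of $W$.
\end{proposition}

The left-hand side is the signature $\sign(W;E)$ of the cup product on $H^2(W,N;E)$. In Subsection~\ref{sub:Three} we show that the right-hand side is a Maslov index, and in Subsection~\ref{sub:Cup} we identify the two forms.

\subsection{Three Lagrangians}\label{sub:Three}

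By a \emph{cell} we mean either a $4$-simplex, oriented like $W$, or one extra symbol $\infty$, with $\partial\infty:=-N$. Each tetrahedron $\Delta$, with either orientation, lies in the boundary of exactly one cell $P(\Delta)$. We write $|\Delta|$ for the unoriented tetrahedron. A \emph{flag} is a pair $(\Delta,f)$, with $\Delta$ an oriented tetrahedron and $f\in\partial\Delta$. Set
\[(F,s)=\bigoplus_{(\Delta,f)}(T_f,s_f)=\bigoplus_PF_{\partial P},\]
where $P$ now runs over all cells. This space contains three Lagrangians.
\begin{itemize}
\item $\cA=\bigoplus_P\cA_{\partial P}$. An element is a cocycle $a^\Delta\in C^2(\Delta;T)$ for each oriented tetrahedron.
\item $\cB=\bigoplus_P\cB_{\partial P}$. An element is a cochain $b^P\in C^2(\partial P;T)$ for each cell.
\item $\cC=\{w\mid w^{(-\Delta,-f)}=-w^{(\Delta,f)}\}$. An element is a cochain $c^{|\Delta|}\in C^2(\Delta;T)$ for each unoriented tetrahedron.
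\end{itemize}
Their components at the flag $(\Delta,f)$ are $a^\Delta(f)$, $b^{P(\Delta)}(f)$ and $c^{|\Delta|}(f)$.

\begin{lemma}\label{lem:RHS}
The right-hand side of Proposition~\ref{prop:Local} equals $\mu(\cA,\cB,\cC)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:EtaIsM}, it equals $m(\cA,\cB)$. By Lemma~\ref{lem:Maslov}, it suffices to check that the other two terms vanish.

The map $U_\cB U_\cC^{-1}$ permutes the summands $T_f^+$ of $F^+$ by identity maps, as the two minus signs cancel. Its spectrum is invariant under conjugation, so $m(\cB,\cC)=0$.

Next, write $L_\Delta$ as the graph of $R\colon\bigoplus_{f\in\partial\Delta}T_f^-\to\bigoplus_{f\in\partial\Delta}T_f^+$. Then $L_{-\Delta}$ is the graph of $R^{-1}$. On the summands of $F^+$ belonging to $\pm\Delta$, the map $U_\cC U_\cA^{-1}$ is $(x,y)\mapsto(-Ry,-R^{-1}x)$. This is an involution, so $m(\cC,\cA)=0$.
\end{proof}

\subsection{Comparison with the cup product}\label{sub:Cup}

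Let $\mathcal{D}$ be the vector space of tuples consisting of cochains
\[z\in C^2(W;\cL),\qquad y^P\in C^1(\partial P;\cL),\qquad y^{|\Delta|}\in C^1(\Delta;\cL),\]
with one $y^P$ per cell and one $y^{|\Delta|}$ per unoriented tetrahedron, subject to the conditions
\[y^\infty=0,\qquad\delta\ul{y}^P=\ul z|_{\partial P},\qquad\delta\ul y^{|\Delta|}=\ul z|_\Delta.\]
Such a tuple determines a relative cocycle $\ul z\in Z^2(W,N;E)$. It also determines a triple
\begin{equation}\label{eq:abc}
a^\Delta=\delta(y^{|\Delta|}-y^{P(\Delta)}),\qquad b^P=\delta y^P-z,\qquad c^{|\Delta|}=z-\delta y^{|\Delta|}
\end{equation}
in $\cA\oplus\cB\oplus\cC$ with $a+b+c=0$.

\begin{lemma}\label{lem:Onto}
Every relative cocycle, and every triple with $a+b+c=0$, comes from an element of $\mathcal{D}$.
\end{lemma}
\begin{proof}
By transversality, $w\mapsto\ul w$ is onto in positive degrees. An $E$-valued $2$-cocycle is exact on each simplex, and the first claim follows.

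Now suppose that $a+b+c=0$. Since $a^\Delta$ is a cocycle, the formula
\[\nu(\Delta):=\delta c^{|\Delta|}(\Delta)=-\delta b^{P(\Delta)}(\Delta)\]
defines $\nu\in C^3(W;\cL)$. It is closed, because it is exact on the boundary of each $4$-simplex. Vertex links in $W$ are $3$-spheres or $3$-balls, so $H^3(W;\cL)=0$ by~\eqref{eq:Links}. Choose $z$ with $\delta z=\nu$. Then $b^P+z$ is a cocycle on $\partial P$, and $z-c^{|\Delta|}$ is a cocycle on $\Delta$.

Vertex links in $\partial P$ are $2$-spheres, including when $P=\infty$. Thus~\eqref{eq:Links} gives $H^2(\partial P;\cL)=0=H^2(\Delta;\cL)$, and we can solve~\eqref{eq:abc} for $y^P$ and $y^{|\Delta|}$. Finally, extend $y^\infty$ to a cochain $y$ on $W$, subtract $y$ from all the $y^P$ and $y^{|\Delta|}$, and subtract $\delta y$ from $z$. This achieves $y^\infty=0$ without changing $(a,b,c)$.
\end{proof}

\begin{lemma}\label{lem:Cup}
For two elements of $\mathcal{D}$, we have $s(a,b')=\langle\ul z\cup\ul z',[W,N]\rangle$.
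\end{lemma}
\begin{proof}
For each oriented tetrahedron, choose $x^\Delta\in C^0(\Delta;E)$ with $\delta x^\Delta=\ul y^{P(\Delta)}-\ul y^{|\Delta|}$. For an oriented triangle $f$, set
\[\zeta^f=\sum_{\Delta\,:\,f\in\partial\Delta}(x^\Delta-x^{-\Delta})|_f.\]
Then $\delta\zeta^f$ is the sum of the $(\ul y^{P(\Delta)}-\ul y^{P(-\Delta)})|_f$, which telescopes to zero as one goes around $f$. So $\zeta^f$ is a constant element of $E$, and $\zeta^{-f}=-\zeta^f$. We show that both sides of the lemma equal $\sum_{|f|}[\zeta^f,\ul z'(f)]$, where the sum is over unoriented triangles.

Since $\cA$ is isotropic, $s(a,b')=-s(a,c')$. Applying~\eqref{eq:Key} and then $\delta\delta y'^{|\Delta|}=0$, we obtain
\[s(a,b')=\sum_{(\Delta,f)}\sum_{l\in f}[x_l^\Delta,c'^{|\Delta|}(f)_l]=\sum_{(\Delta,f)}\sum_{l\in f}[x_l^\Delta,z'(f)_l]=\sum_{|f|}[\zeta^f,\ul z'(f)].\]
For the other side, we use the Alexander--Whitney product formed with $[-,-]$. As $\ul z'$ is closed and $y^\infty=0$, Stokes' formula gives
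\begin{align*}
\langle\ul z\cup\ul z',[W,N]\rangle&=\sum_\Delta\langle\ul y^{P(\Delta)}\cup\ul z',\Delta\rangle=\sum_\Delta\langle\delta x^\Delta\cup\ul z',\Delta\rangle\\
&=\sum_{(\Delta,f)}\langle x^\Delta\cup\ul z',f\rangle=\sum_{|f|}[\zeta^f,\ul z'(f)].
\end{align*}
Here $\Delta$ runs over all oriented tetrahedra. The second equality holds because the terms involving $\ul y^{|\Delta|}$ cancel between $\Delta$ and $-\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Local}]
Pulling back a Hermitian form by a surjection does not change its signature. Lemmas~\ref{lem:Onto} and~\ref{lem:Cup} therefore give $\sign(W;E)=\mu(\cA,\cB,\cC)$, and Lemma~\ref{lem:RHS} concludes the proof.
\end{proof}

\section{The rho invariant}\label{sec:Rho}

In Subsection~\ref{sub:Average} we average the local formula, in Subsection~\ref{sub:Unique} we characterise $\rho$, and in Subsection~\ref{sub:Proof} we prove Theorem~\ref{thm:Main}.

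\subsection{Averaging}\label{sub:Average}

On a simplex, every cocycle has the form $g_{ij}=u_i^{-1}u_j$. For a generic cocycle of this form on the oriented simplex $P=[0,1,2,3,4]$, set $\kappa(u_0,\ldots,u_4)=\eta(\partial P,g)$. This is a bounded Borel function, invariant under simultaneous left multiplication. It is alternating, because Construction~\ref{cons:S} depends on the order of the vertices only through the orientation. For a tetrahedron $\Delta=[0,1,2,3]$ with a generic cocycle, define
\begin{equation}\label{eq:Phi}
\Phi(g|_\Delta)=\int_{U(d)}\kappa(x,u_0,u_1,u_2,u_3)\,dx.
\end{equation}

\begin{lemma}\label{lem:Kappa}
The following assertions hold.
\begin{enumerate}
\item If $u_0,\ldots,u_4$ are independent random matrices, almost surely generic, and two of them have the same law, then $\kappa(u_0,\ldots,u_4)$ has mean zero.
\item If $d=1$, then $\kappa=0$.
\end{enumerate}
\end{lemma}
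\begin{proof}
Exchanging the two variables preserves the joint law and changes the sign of $\kappa$. This proves (1).

For (2), choose square roots $v_l$ of the $u_l$ and use the coordinates $r_l=v_lq_l$. The equations in~\eqref{eq:Coord} become $\sum\overline v_lr_l=0=\sum v_lr_l$, so each $T_\sigma$ is invariant under conjugation of the $r_l$. Each $T_f^+$ is either $0$ or $T_f$. Thus $\partial_\pm$ and $S(g)$ are real, and the spectrum of $S(g)$ is invariant under conjugation.
\end{proof}

We will use the following triangulation $Z(N)$ of $[0,1]\times N$. Inductively on the simplices $\sigma$ of $N$, cone off $(\{0\}\times\sigma)\cup([0,1]\times\partial\sigma)$ from the barycentre of $\{1\}\times\sigma$. The bottom is the given triangulation, the top is its barycentric subdivision, and no new edge is a loop. The second barycentric subdivision is simplicial. Using two such collars, we see that any triangulation of the boundary of a $4$-manifold extends to the interior without creating new loops.

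Suppose that $N$ is triangulated without loops and that $g$ has holonomy $\alpha$. Let $G\subset U(d)$ be a closed subgroup containing the scalars and the values of $g$. Set
\[r(N,\alpha)=\int\eta(N,g^u)\,du,\]
where the $u_v$ are independent and Haar distributed in $G$. Since $G$ contains the scalars, $g^u$ is almost surely generic.

\begin{lemma}\label{lem:r}
The number $r(N,\alpha)$ is independent of the triangulation, of $g$ and of $G$. It satisfies~\eqref{eq:APS}, and $r(N,\alpha\otimes1_k)=k\,r(N,\alpha)$, where $1_k$ is the trivial representation of rank $k$.
\end{lemma}
\begin{proof}
For $G=U(d)$, independence of $g$ follows from the invariance of Haar measure.

Let $W$ be a $4$-manifold triangulated without loops, with a $G$-valued cocycle $g$ of holonomy $\alpha$. Choose the $u_v$ independently, each being Haar distributed either in $G$ or in $U(d)$. On a $4$-simplex, write $g_{ij}=v_i^{-1}v_j$ with $v_i\in G$. The five matrices $v_iu_i$ are independent and have at most two different laws. By Lemma~\ref{lem:Kappa}(1), integrating Proposition~\ref{prop:Local} gives
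\[d\sign W-\sign_\alpha W=\int\eta(\partial W,g^u)\,du.\]
Take $W=[0,1]\times N$, whose signatures vanish, with arbitrary triangulations without loops at the two ends. Using $G$ at one end and $U(d)$ elsewhere proves the independence statement. General $W$ then gives~\eqref{eq:APS}.

For the last claim, compute $r(N,\alpha\otimes1_k)$ with $G=U(d)\otimes1$, and note that $S(g\otimes1)$ is the sum of $k$ copies of $S(g)$.
\end{proof}

\subsection{A characterisation of the rho invariant}\label{sub:Unique}

The only analytic estimate that we need is the following one. The argument is that of Cheeger and Gromov~\cite{ChG}.

\begin{lemma}\label{lem:Bound}
For each closed $3$-manifold $N$, there is a constant $C_N$ such that $|\rho(N,\alpha)|\le C_Nd$ for all $d$ and all $\alpha\colon\pi_1(N)\to U(d)$.
\end{lemma}
\begin{proof}
Fix a metric, and let $D$ and $D_\alpha$ be the untwisted and twisted odd signature operators. Up to sign, $\rho(N,\alpha)$ equals
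\[\frac1{\sqrt\pi}\int_0^\infty x^{-1/2}\big(\Tr D_\alpha e^{-xD_\alpha^2}-d\Tr De^{-xD^2}\big)\,dx.\]
For $j=0,1$, the kernel of $D_\alpha^je^{-xD_\alpha^2}$ on the diagonal is $\sum_{\gamma\in\pi_1(N)}k^j_x(p,\gamma p)\otimes\alpha(\gamma)$, where $k_x^j$ is the untwisted kernel on the universal cover. For $0<x\le1$, we have the standard Gaussian estimate
\[|k_x^j(p,p')|\le Cx^{-2}e^{-\operatorname{dist}(p,p')^2/(Cx)};\]
see~\cite{CGT}. Moreover, $\pi_1(N)$ grows at most exponentially.

In the integrand, the terms with $\gamma=1$ cancel. As $|\operatorname{tr}\alpha(\gamma)|\le d$, the remaining terms are $O(d\,e^{-c/x})$ on $(0,1]$ for some $c>0$, uniformly in $\alpha$. On $[1,\infty)$, an eigenvalue $\lambda$ contributes at most $\operatorname{erfc}|\lambda|\le e^{-\lambda^2}$ in absolute value. The estimate for $j=0$ and $x=1$ gives $\Tr e^{-D_\alpha^2}\le C'd$, and the lemma follows.
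\end{proof}

\begin{proposition}\label{prop:Unique}
Let $r(N,\alpha)\in\R$ be an invariant of closed oriented $3$-manifolds with flat unitary bundles, additive under disjoint union. Suppose that $r$ satisfies~\eqref{eq:APS}, that $r(N,\alpha\otimes1_k)=k\,r(N,\alpha)$, and that $|r(N,\alpha)|/\dim\alpha$ is bounded for each fixed $N$. Then $r=\rho$.
\end{proposition}
\begin{proof}
Set $\epsilon(N,\alpha)=(\rho(N,\alpha)-r(N,\alpha))/\dim\alpha$. It vanishes on boundaries, is unchanged by tensoring with $1_k$, and is bounded for each fixed $N$ by Lemma~\ref{lem:Bound}.

Fix a connected $N$ with group $\pi$, and a representation $\alpha$. Pulling back the representation $\alpha\boxtimes\alpha$ of $\pi\times\pi$, the invariant $\epsilon$ defines a homomorphism
\[\ell\colon H_3(\pi\times\pi;\Z)\cong\Omega_3(\pi\times\pi)\to\R.\]
We claim that $\ell(a\times z)=0$ for $a\in H_1(\pi)$ and $z\in H_2(\pi)$. Represent $z$ by a closed surface $Y$. All the multiples $ka\times z$ are represented by maps from the same manifold $S^1\times Y$. Hence $k\,\ell(a\times z)$ is bounded in $k$, which proves the claim. Similarly $\ell(z\times a)=0$.

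By the K\"unneth theorem, the image of $[N]$ under the diagonal map is rationally equal to $[N]\times1+1\times[N]$ plus a combination of such classes. Consequently,
\[\epsilon(N,\alpha\otimes\alpha)=\epsilon(N,\alpha\otimes1_d)+\epsilon(N,1_d\otimes\alpha)=2\epsilon(N,\alpha).\]
Iterating, we find that $2^k\epsilon(N,\alpha)$ is bounded in $k$. So $\epsilon(N,\alpha)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}\label{sub:Proof}

Since $S(g)$ has size $2d\,\#N$, we have $|r(N,\alpha)|\le2d\,\#N$. Lemma~\ref{lem:r} and Proposition~\ref{prop:Unique} give $r=\rho$, which is the first assertion.

For the second, extend $g$ over $Z(N)$. Take $u_v=1$ at the bottom vertices, and take independent Haar distributed $u_v\in U(d)$ at the top vertices. Then $g^u$ is almost surely generic, and we integrate Proposition~\ref{prop:Local}. A $4$-simplex with at least two top vertices contributes zero, by Lemma~\ref{lem:Kappa}(1). The remaining $4$-simplices are the cones on the bottom tetrahedra $\Delta$. Such a cone has $-\Delta$ in its boundary, so it contributes $-\Phi(g|_\Delta)$. We obtain
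\[0=-\sum_\Delta\Phi(g|_\Delta)-r(N,\alpha)+\eta(N,g),\]
as required. The third assertion follows from Lemma~\ref{lem:Kappa}(2). \qed

\section{Twisted signatures, Casson--Gordon invariants and von Neumann invariants}\label{sec:App}

Subsections~\ref{sub:Twisted}, \ref{sub:CG} and~\ref{sub:L2} contain the proofs of Theorems~\ref{thm:Twisted}, \ref{thm:CG} and~\ref{thm:L2} respectively.

\subsection{Twisted signature functions}\label{sub:Twisted}

Let $\cO$ be the ring of germs at $0$ of real-analytic functions $\R\to\C$, in the variable $\theta$. An analytic family $\beta_\theta$ of representations $\pi_1(N)\to U(d)$ gives a linking form on the torsion submodule of $H_1(N;\cO^d_\beta)$. Like the Blanchfield form, it is defined by Poincar\'e duality, the inverse Bockstein and evaluation. It splits as a sum of forms
\[(x,y)\mapsto\epsilon_jx\overline y\,\theta^{-n_j}\quad\text{on }\cO/(\theta^{n_j}),\qquad\epsilon_j=\pm1,\ n_j\geq1.\]
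In dimension three, the results of Farber and Levine~\cite[Theorem~1.5 and Section~7]{FL}, stated there for the Poincar\'e dual form, say that for all small $\theta\neq0$,
\begin{equation}\label{eq:FL}
\rho(N,\beta_\theta)-\rho(N,\beta_0)=\varepsilon\sum_j\epsilon_j\sgn(\theta)^{n_j}.
\end{equation}
Here $\varepsilon=\pm1$ is a universal sign that depends only on conventions.

\begin{proof}[Proof of Theorem~\ref{thm:Twisted}]
Fix $\omega\in S^1$ and set $\beta_\theta=\alpha_{\omega e^{\ii\theta}}$. The map $\LC\to\cO$ given by $t\mapsto\omega e^{\ii\theta}$ is flat, so the linking form of $\beta$ is $\Bl_\alpha(N)\otimes\cO$. The signature jump of $\Bl_\alpha(N)$ at $\omega$, in the sense of~\cite{BCP1}, is $\sum_{n_j\text{ odd}}\epsilon_j$. By~\eqref{eq:FL}, the function $\omega\mapsto\rho(N,\alpha_\omega)$ is a step function whose jumps are $2\varepsilon$ times these numbers. The jumps of a step function on the circle sum to zero. A non-singular linking form over $\LC$ is representable if and only if its total signature jump vanishes~\cite[Corollary~5.15]{BCP1}. Hence $\Bl_\alpha(N)$ is representable.

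Let $A(t)$ represent it. Over $\cO$, the matrix $A(\omega e^{\ii\theta})$ is congruent to a diagonal matrix whose non-unit entries are $\epsilon_j\theta^{n_j}$, for a splitting of the linking form as above. So for small $\theta\neq0$,
\[\sign A(\omega e^{\ii\theta})-\sign A(\omega)=\sum_j\epsilon_j\sgn(\theta)^{n_j}.\]
It follows that $\rho(N,\alpha_\omega)-\varepsilon\sign A(\omega)$ is locally constant on $S^1$, hence constant.

To find $\varepsilon$, take the $0$-surgery on the trefoil with its abelianisation. It bounds a $4$-manifold with fundamental group $\Z$, whose intersection matrix $B(t)$ has non-constant signature. By our convention $-B(t)$ represents the Blanchfield form, so~\eqref{eq:APS} gives $\varepsilon=1$.

The constant is now evaluated at $\omega=1$ using Theorem~\ref{thm:Main}(2). The last assertion follows from the identity $\sigma^{av}_{N,\alpha}(\omega)=\sign^{av}A(\omega)-\sign^{av}A(1)$ of~\cite{BCP1}.
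\end{proof}

\subsection{Casson--Gordon signatures}\label{sub:CG}

Recall the definition of $\tau(K,\chi)$. For some $k>0$, the union of $k$ copies of $M_n$ bounds a $4$-manifold $W$ over $\Z\times\Z_m$. One subtracts the Witt class of the ordinary intersection form of $W$ from that of its $\C(t)$-valued intersection form, and divides by $k$. Radicals are factored out, so no hypothesis on $\chi$ is needed.

\begin{proof}[Proof of Theorem~\ref{thm:CG}]
For all but finitely many $\omega$, the substitution $t=\omega$ preserves the ranks of the coboundary maps of $(W,\partial W)$ and of the cup product form. For such $\omega$, equation~\eqref{eq:APS} gives
\[\sign^{av}_\omega\tau(K,\chi)=\frac1k\big(\sign_{\psi_\omega}W-\sign W\big)=-\rho(M_n,\psi_\omega).\]
Theorem~\ref{thm:Main}(3) yields the second assertion. Taking one-sided limits, we get $\sign^{av}_\omega\tau(K,\chi)=-\rho^{av}(M_n,\psi_\omega)$ for every $\omega$. The first assertion follows from Theorem~\ref{thm:Twisted}, since $\Phi=0$ in rank one.
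\end{proof}

\begin{remark}
In rank one, Construction~\ref{cons:S} is very explicit. On a tetrahedron, write $g_{ij}=u_i^{-1}u_j$ with $u_i\in S^1$. The line $T_f$ is spanned by the divided difference $e_f$, whose $i$-th entry is $\prod_{j\in f\setminus\{i\}}(u_i-u_j)^{-1}$. By~\eqref{eq:Scalar}, we have $T_f^+=T_f$ exactly when the points of $f$ are in counterclockwise order. If $f_l$ is the face opposite to $l$, then
\[\sum_lc_le_{f_l}=0\quad\Longleftrightarrow\quad\sum_lc_l=0=\sum_lc_lu_l.\]
So each block of $S(g)$ is the solution of a $2\times2$ linear system.

In Theorem~\ref{thm:CG}, one can triangulate $M_K$ from a diagram, lift to $M_n$, and choose the $g_{ij}$ to be roots of unity. Then $S(g)$ has cyclotomic entries. As $\Omega_3(\Z_m)=\Z_m$, we have $\eta(M_n,g)\in\frac1m\Z$. Once the eigenvalue $1$ has been factored out, approximations of the other eigenvalues therefore determine $\eta(M_n,g)$ exactly.
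\end{remark}

\begin{example}
Let $\zeta=e^{2\pi\ii/3}$ and $N=S^3/\langle\zeta\rangle$. View $S^3$ as the join of two triangles with vertices $a_j$ and $b_k$, where $j,k\in\Z_3$. Then $N$ has three tetrahedra $[a_0,a_1,b_k,b_{k+1}]$. The labels $u(a_j)=\zeta^j$ and $u(b_k)=-\zeta^{k+2}$ define a generic cocycle on $N$ with non-trivial holonomy. Up to a constant factor, the characteristic polynomial of $S(g)$ is
\[3\lambda^6+(\zeta^2-3\zeta)\lambda^4-2\zeta^2\lambda^3+(\zeta^2-3)\lambda^2+3\zeta.\]
One root is $1$, and the other five have arguments close to $69.5^\circ$, $76.8^\circ$, $193.5^\circ$, $223.2^\circ$ and $277.0^\circ$. The product of the roots is $\zeta$, so the arguments add up to exactly $840^\circ$. Hence $\eta(N,g)=5-\frac{840}{180}=\frac13$, which is the known rho invariant of this lens space.
\end{example}

\subsection{Cheeger--Gromov invariants}\label{sub:L2}

We use the topological description of $\rho^{(2)}$ from~\cite{CW}; see also~\cite[Section~2]{Cha}. There are a group $\Gamma'\supset\Gamma$ and a $4$-manifold $W$ over $\Gamma'$ with boundary $(N,\varphi)$, and
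\[\rho^{(2)}(N,\varphi)=\sign W-\sign^{(2)}_{\Gamma'}W.\]

For a group $G$, let $\mathcal{N}G$ be its von Neumann algebra and let $\cU$ be the algebra of affiliated operators. We recall three facts about finitely generated projective $\cU$-modules; see~\cite[Chapter~8]{Luck} and~\cite[Section~5]{COT}.
\begin{enumerate}
\item They are closed under kernels, images and cokernels, so their exact sequences split. They have an additive real dimension, which vanishes only on the zero module.
\item Each has the form $p\,\cU^k$ for a projection $p\in M_k(\mathcal{N}G)$. Spectral projections split a Hermitian form into positive, negative and null parts, and this defines its signature. A non-singular positive form is isometric to the standard one, whose isometries are the unitaries of $pM_k(\mathcal{N}G)p$.
\item Dimensions, signatures and spectral measures are preserved under induction along injective group homomorphisms.
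\end{enumerate}
For a unitary $U$, we define $\eta(U)$ as the integral of $1-\theta/\pi$ over $(0,2\pi)$ against the spectral measure of $U$ given by the trace. We call a $G$-valued cocycle \emph{generic} if each $g_{ij}$ has infinite order. In that case $1-g_{ij}$ is invertible in $\cU$.

Replace $\C^d$ by $\cU$, with $\langle x,y\rangle=y^*x$, and replace $d$ by $1$. Apart from the proof of Lemma~\ref{lem:Maslov}, the only linear algebra used in Sections~\ref{sec:Lag} and~\ref{sec:Local} is that listed in (1) and (2). In the proof of that lemma, the commuting case is obtained by integrating the scalar case against the joint spectral measure. The tensor product $H\otimes H$ is taken over $G\times G$, and $e(U\otimes1,V\otimes1)=e(U,V)$ because the trace is multiplicative on tensor products. The rest of the proof is unchanged. Thus $\eta(N,g)$ is defined for generic $G$-valued cocycles, it satisfies $|\eta(N,g)|\le2\,\#N$, and Proposition~\ref{prop:Local} becomes
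\begin{equation}\label{eq:LocalL2}
\sign^{(2)}_GW-\sign W=\sum_P\eta(\partial P,g)-\eta(N,g).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
Take $W$ and $\Gamma'$ as above. Extend the triangulation over $W$ without loops, and extend $g$ to a $\Gamma'$-valued cocycle. Let $G$ be the free product of $\Gamma'$ with the free group on one generator $u_v$ per vertex of $W$. The $G$-valued cocycle $g^u$ is generic. Its holonomy is conjugate to that of $g$, so by (3) the left-hand side of~\eqref{eq:LocalL2} for $g^u$ is $-\rho^{(2)}(N,\varphi)$.

On a $4$-simplex $P$, write $g_{ij}=v_i^{-1}v_j$ with $v_i\in\Gamma'$. The five elements $w_i=v_iu_i$ freely generate a free subgroup of $G$, and $g^u_{ij}=w_i^{-1}w_j$. By (3), we may compute $\eta(\partial P,g^u)$ over this subgroup, and it is invariant under the automorphism exchanging $w_0$ and $w_1$. This exchange has the same effect as reversing the orientation of $P$. Hence $\eta(\partial P,g^u)=0$.

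Equation~\eqref{eq:LocalL2} now reads $\rho^{(2)}(N,\varphi)=\eta(N,g^u)$. By (3), the right-hand side can be computed over the subgroup $\Gamma*\mathbb{F}$ of $G$. Its absolute value is at most $2\,\#N$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APS} M. Atiyah, V. Patodi and I. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).
\bibitem{BHK} H. Boden, C. Herald and P. Kirk, \emph{The Calder\'on projector for the odd signature operator and spectral flow calculations in 3-dimensional topology}, Contemp. Math. 366 (2005).
\bibitem{BHKK} H. Boden, C. Herald, P. Kirk and E. Klassen, \emph{Gauge theoretic invariants of Dehn surgeries on knots}, Geom. Topol. 5 (2001).
\bibitem{BCP1} M. Borodzik, A. Conway and W. Politarczyk, \emph{Twisted Blanchfield pairings and twisted signatures I: Algebraic background}, arXiv:2111.10632.
\bibitem{BCP2} M. Borodzik, A. Conway and W. Politarczyk, \emph{Twisted Blanchfield pairings and twisted signatures II: Relation to Casson--Gordon invariants}, arXiv:1809.08791.
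\bibitem{BCP3} M. Borodzik, A. Conway and W. Politarczyk, \emph{Twisted Blanchfield pairings and twisted signatures III: Applications}, Glasg. Math. J. (2024).
\bibitem{CLM} S. Cappell, R. Lee and E. Miller, \emph{On the Maslov index}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{CG86} A. Casson and C. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. 62 (1986).
\bibitem{Cha} J. C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{CW} S. Chang and S. Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. 7 (2003).
\bibitem{ChG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985).
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).
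\bibitem{CF} D. Cimasoni and V. Florens, \emph{Generalized Seifert surfaces and signatures of colored links}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{COT} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).
\bibitem{FL} M. Farber and J. Levine, \emph{Jumps of the eta-invariant}, Math. Z. 223 (1996).
\bibitem{Gilmer} P. Gilmer, \emph{Slice knots in $S^3$}, Quart. J. Math. 34 (1983).
\bibitem{IT} N. Ivanov and V. Turaev, \emph{A canonical cocycle for the Euler class of a flat vector bundle}, Soviet Math. Dokl. 26 (1982).
\bibitem{KL} P. Kirk and M. Lesch, \emph{On the rho invariant for manifolds with boundary}, Algebr. Geom. Topol. 3 (2003).
\bibitem{Lim} G. Lim, \emph{Enhanced bounds for rho-invariants for both general and spherical 3-manifolds}, arXiv:2103.12889.
\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
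\bibitem{MM} S. Matsumoto and S. Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. 94 (1985).
\bibitem{Meyer} W. Meyer, \emph{Die Signatur von Fl\"achenb\"undeln}, Math. Ann. 201 (1973).
\bibitem{Neumann} W. Neumann, \emph{Combinatorics of triangulations and the Chern--Simons invariant for hyperbolic 3-manifolds}, in: Topology '90, de Gruyter, 1992.
\bibitem{Powell} M. Powell, \emph{Twisted Blanchfield pairings and symmetric chain complexes}, Q. J. Math. 67 (2016).
\bibitem{RS} A. Ranicki and D. Sullivan, \emph{A semi-local combinatorial formula for the signature of a $4k$-manifold}, J. Differential Geom. 11 (1976).
\bibitem{Thomas} T. Thomas, \emph{The Maslov index as a quadratic space}, Math. Res. Lett. 13 (2006).
\bibitem{Toffoli} E. Toffoli, \emph{The Atiyah--Patodi--Singer rho invariant and signatures of links}, Proc. Edinb. Math. Soc. 65 (2022).
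\bibitem{Wall} C. T. C. Wall, \emph{Non-additivity of the signature}, Invent. Math. 7 (1969).
\end{thebibliography}
\end{document}
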